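\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\co}{\colon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\sgrad}{sgrad}
\DeclareMathOperator{\supp}{supp}

\title[Ergodic perturbations and reversible Finsler metrics]
{Ergodic perturbations of superintegrable systems and
reversible Finsler metrics on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{37J40, 53C60, 37A25, 37D30}
\keywords{Finsler metric, geodesic flow, symmetric space,
degenerate integrable system, ergodicity, partial hyperbolicity}

\begin{document}

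\begin{abstract}
We prove that an integrable Hamiltonian system with $n$ degrees of freedom
and at most $n-4$ frequencies has $C^\infty$-small perturbations that are
ergodic, with positive metric entropy, on a whole energy surface.
The frequencies may depend on the actions in any way, and the perturbation
can respect time reversal. It follows that the round sphere $S^n$, $n\ge5$,
and every compact symmetric space whose dimension exceeds its rank by at
least four, is a $C^\infty$ limit of reversible Finsler metrics with ergodic
geodesic flows. The ergodic metrics found by Katok in 1973 are
non-reversible and are confined to rank one.
\end{abstract}

\maketitle

\section{Introduction}

The paper has three results, each of which leads to the next.
We begin with a loose account, starting from the geometric end.
Exact statements are in the second half of this section.

All geodesics of the round sphere are closed, so its geodesic flow is very
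far from ergodic. In 1973 Katok \cite{Ka} showed that it nevertheless
becomes ergodic after an arbitrarily small perturbation, if the new metric
is allowed to be Finsler. The same holds for the other compact symmetric
spaces of rank one. His construction begins by adding a weak wind, namely
a small Killing field, see also \cite{Zi}. The resulting metrics are
therefore \textit{non-reversible}: the length of a path depends on the
direction of travel. There is a reversible variant, but it is not ergodic.
It has two large ergodic components, exchanged by the map $v\mapsto-v$,
and a leftover set of positive measure, see \cite{Schr}.

This leaves two questions. Can a small \textit{reversible} perturbation be
ergodic? And is there any small ergodic perturbation of a symmetric space of
\textit{higher rank}, for example of the group $SU(3)$?
We know of no example of either kind in the literature.
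The method of \cite{AK,Ka} requires approximation by periodic flows, and
this is not available when the frequencies vary from one invariant torus
to another. In higher rank they vary from the start.
For a flat torus, KAM theory shows that the answer to the second question
is no.

Later work produced chaos on small sets. Burago and Ivanov \cite{BI}
obtained positive metric entropy by a reversible Finsler perturbation of
the round $S^4$. Berger and Turaev \cite{BT} obtained it for area-preserving
maps close to the identity, and Burago, Chen and Ivanov \cite{BCI} for
perturbations of any integrable Hamiltonian. See \cite{Rich} for recent
flexibility results on nearly round Riemannian two-spheres.
These results do not give ergodicity.

We answer both questions positively for all compact symmetric spaces whose
dimension exceeds the rank by at least four, see Theorem \ref{t:finsler}.
The only feature of these spaces that matters is that the invariant tori of
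the geodesic flow have dimension at most $n-4$, where $n$ is the number of
degrees of freedom. Theorem \ref{t:integrable} says that every integrable
system with this property has small ergodic perturbations.

\medskip

The proof has two parts. In the first one we use the spare degrees of
freedom to install a slow copy of the geodesic flow of a hyperbolic surface.
Locally this is done as in \cite[Lemma 5.1]{BI}, by placing the surface in
$\R^3$ and passing to cotangent bundles. We fill almost all of the energy
surface with such copies and join them by thin tubes. After a small
perturbation, almost all of the energy surface becomes a single product of
the hyperbolic flow and a connected integrable system.

In the second part, which is Theorem \ref{t:split}, we couple the two
factors. The coupling is placed on finitely many homoclinic orbits, where
its effect can be computed exactly. Localized perturbations of this kind are
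standard in the study of accessibility \cite{SW,DW}, and combining homoclinic
excursions with the inner dynamics is familiar from Arnold diffusion
\cite{NP,GLS}. A theorem of Burns and Wilkinson \cite{BW} then gives a large
ergodic component. Finally we pass to a limit, in the spirit of
\cite{AK} and \cite{HPT}.

\medskip

We turn to the formal statements. Smooth means $C^\infty$.

\subsection*{Split energy surfaces}
Let $H$ be a smooth function on a symplectic manifold $(X^{2n},\omega)$.
Its \textit{energy surface} is $Y=\{H=1\}$. We always assume that $Y$ is
compact and that $1$ is a regular value. Ergodicity and entropy refer to
the normalized Liouville measure on $Y$. Perturbations of $H$ are supported
in a fixed compact neighborhood of~$Y$.

Fix a closed orientable surface $N$ of curvature $-1$. We denote points of
$T^*N$ by $\xi$ and their norms by $|\xi|$.

Let $C$ be a connected symplectic manifold and $\rho\co C\to(0,\infty)$
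a smooth function without critical points. We call $\rho$ \textit{quiet} if
its Hamiltonian flow has a smooth proper first integral
$\sigma\co C\to[0,\infty)$, and all Lyapunov exponents of all its
compactly supported invariant measures are zero.

We say that $Y$ \textit{splits} if an open set $\cO\subset X$ can be
symplectically identified with an open subset of $(T^*N\setminus0)\times C$
so that $Y\cap\cO$ has full measure in $Y$ and
$$
 Y\cap\cO=\{(\xi,c)\in T^*N\times C: |\xi|=\rho(c)\}
$$
for a quiet function $\rho$. An anti-symplectic involution $\tau$ of $X$ is
\textit{compatible} with the splitting if it preserves $H$ and $\cO$ and has
the form $\tau(\xi,c)=(-\xi,\tau_C(c))$ on $\cO$.

\begin{theorem}\label{t:split}
If the energy surface of $H$ splits, then $H$ is a $C^\infty$ limit of
Hamiltonians whose flows on their energy surfaces are ergodic and have
positive metric entropy.

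If $\tau$ is compatible with the splitting, then these Hamiltonians can be
chosen $\tau$-invariant.
\end{theorem}

\subsection*{Degenerate integrable systems}
We say that $H$ is \textit{integrable with $k$ frequencies} if an open set
$X^\circ\subset X$ carries a free Hamiltonian action of the torus $\T^k$,
with moment map $I\co X^\circ\to\R^k$, such that
\begin{enumerate}
\item $H=h\circ I$ on $X^\circ$ for a smooth function $h$;
\item $Y^\circ=Y\cap X^\circ$ is connected and has full measure in $Y$.
\end{enumerate}
For $k<n$ such systems are called degenerate or superintegrable,
see \cite{Ne}. Nothing is assumed about the function $h$.

A \textit{reversal} is an anti-symplectic involution $\tau$ of $X$ that
preserves $H$ and $X^\circ$, satisfies $I\circ\tau=A\circ I$ for a linear
map $A$, and sends no $\T^k$-orbit to itself.

\begin{theorem}\label{t:integrable}
Let $H$ be integrable with $k\le n-4$ frequencies. Then $H$ is a $C^\infty$
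limit of Hamiltonians whose flows on their energy surfaces are ergodic and
have positive metric entropy.

If $\tau$ is a reversal, then these Hamiltonians can be chosen
$\tau$-invariant.
\end{theorem}

\subsection*{Finsler metrics}
A Finsler metric on $M$ is a family of possibly non-symmetric norms on the
tangent spaces, smooth off the zero section, whose unit spheres have
positive definite second fundamental forms. It is \textit{reversible} if the
norms are symmetric. Convergence of Finsler metrics means $C^\infty$
convergence on compact subsets of $TM\setminus0$.

\begin{theorem}\label{t:finsler}
Let $(M,g)$ be a closed connected Riemannian manifold. Assume that either

(i) $M$ is a symmetric space and $\dim M-\operatorname{rank}M\ge4$, or

(ii) all geodesics of $M$ are closed and $\dim M\ge5$.

\noindent
Then $g$ is a $C^\infty$ limit of reversible Finsler metrics whose geodesic
flows are ergodic and have positive metric entropy.
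\end{theorem}

In particular, for $n\ge5$ there are reversible Finsler metrics on $S^n$
with ergodic geodesic flows and flag curvatures arbitrarily close to~1.

\begin{remark*}
Theorem \ref{t:finsler} covers all simply connected compact symmetric spaces
except eight: $S^2$, $S^3$, $S^4$, $\mathbb{CP}^2$, $SU(3)/SO(3)$,
$S^2\times S^2$, $S^2\times S^3$ and $S^2\times S^2\times S^2$.
We make no claim about these, nor about Riemannian perturbations.
The number four is spent as follows: three degrees of freedom hold the
surface $N$, and one runs along the tubes.
\end{remark*}

\section{Preliminaries}

We write $\sgrad F$ for the Hamiltonian vector field of $F$, with the
convention $\omega(\sgrad F,\cdot)=-dF$ and $\omega=dp\wedge dq$.
Two Hamiltonians with the same energy surface generate flows on it that
differ by a smooth time change. This affects neither ergodicity nor
positivity of the entropy \cite{Ab}.

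Consider a manifold with a Riemannian metric $Q$, regarded as a quadratic
form. Suppose that the tangent bundle is an orthogonal sum of three smooth
subbundles, the first and the last of rank one, and write
$Q=Q^s+Q^c+Q^u$ accordingly. Let $Z$ be a smooth vector field such that
\begin{equation}\label{e:lie}
 |L_ZQ^s+2Q^s|\le\ep Q,\qquad |L_ZQ^c|\le\ep Q,\qquad
 |L_ZQ^u-2Q^u|\le\ep Q,
\end{equation}
where $L_Z$ is the Lie derivative and $0<\ep\le1/100$.
On the boundary of the cone $K^u_\eta=\{Q^s+Q^c\le\eta Q^u\}$ we have
$$
 L_Z(\eta Q^u-Q^s-Q^c)\ge\bigl(2\eta-\ep(\eta+2)(\eta+1)\bigr)Q^u .
$$
Hence the cones $K^u_{4\ep}$ and $K^u_3$ are strictly forward invariant.
Moreover
\begin{equation}\label{e:expand}
 L_ZQ^u\ge(2-4\ep)Q^u\qquad\text{on }K^u_3 .
\end{equation}
The same holds in backward time for the cones $K^s_\eta$ obtained by
exchanging $s$ and~$u$.

Let $\sim$ be the smallest equivalence relation that identifies two points
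whenever they lie on one trajectory, or their trajectories approach each
other at the rate $O(e^{-|t|/2})$ as $t\to+\infty$ or as $t\to-\infty$.

\begin{lemma}\label{l:hopf}
Assume in addition that the manifold is closed and that $Z$ preserves a
smooth volume. Then the following holds.

(i) Every point lies on a complete curve tangent to $K^u_{4\ep}$ all of whose
points are equivalent.

(ii) If a measurable set $U$ lies in one equivalence class, then every
invariant measurable set has zero or full measure in $U$.
\end{lemma}

\begin{proof}
By the cone criterion there is a continuous invariant splitting
$E^s\oplus E^c\oplus E^u$ such that $E^s\subset K^s_{4\ep}$,
$E^u\subset K^u_{4\ep}$, and nonzero vectors of $E^c$ lie outside
$K^s_3\cup K^u_3$. Thus on $E^c$ we have $Q\le2Q^c$ and
$|L_ZQ^c|\le2\ep Q^c$. So the exponential rates of growth lie in
$[-\ep,\ep]$ on $E^c$, are at least $1-2\ep$ on $E^u$, and at most
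$-1+2\ep$ on $E^s$. For large $T$ the time-$T$ map is therefore partially
hyperbolic and center bunched in the sense of \cite{BW}. Its stable and
unstable leaves are characterized by approach at the rate $O(e^{-|t|/2})$.
The unstable leaves give~(i).

We use the following theorem of Burns and Wilkinson \cite{BW}
(Theorem 2.1 in the arXiv version). Consider a $C^2$ volume-preserving,
partially hyperbolic and center bunched diffeomorphism of a closed manifold.
If a measurable set coincides up to null sets both with a union of stable
leaves and with a union of unstable leaves, then the set of its Lebesgue
density points is a union of stable leaves and a union of unstable leaves.

Let $\varphi$ be a continuous function and $\varphi^\pm$ its upper forward
and backward time averages along the flow. They agree almost everywhere and
are constant on stable and on unstable leaves, respectively. So the theorem
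applies to every sublevel set of $\varphi^+$. The density points of such a set
also form a flow-invariant set, hence a union of equivalence classes.
Thus $\varphi^+$ is almost everywhere constant on $U$.
Since continuous functions are dense in $L^1$, (ii) follows.
\end{proof}

The next lemma allows us to use a quiet system as the middle subbundle.

\begin{lemma}\label{l:metric}
Let $\rho$ be quiet, $V=-\sgrad\rho$, and $\ep>0$. Then $C$ has a complete
Riemannian metric $Q_C$ such that $|L_VQ_C|\le\frac\ep2Q_C$.
\end{lemma}

\begin{proof}
Denote the flow of $V$ by $V^t$. Take any metric $Q_0$ and put
$Q_t=(V^t)^*Q_0$. On the compact invariant set $\{\sigma\le j\}$ all
exponents vanish, so $\|dV^t\|$ grows subexponentially in $|t|$, uniformly
on this set \cite{Sc}. Let $\delta=\ep/4$ and
$Q^{(j)}=\int_{-T}^Te^{-\delta|t|}Q_t\,dt$. Integration by parts gives
$$
 |L_VQ^{(j)}|\le\delta Q^{(j)}+e^{-\delta T}(Q_T+Q_{-T}) .
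$$
For large $T$ this is at most $\frac\ep2Q^{(j)}$ on $\{\sigma\le j\}$.
Combine the metrics $Q^{(j)}$ by a partition of unity depending only on
$\sigma$, and add $d\sigma^2$ to make the result complete.
Both operations preserve the inequality, since $\sigma$ is invariant.
\end{proof}

We also need a known fact about sums of Cantor sets, cf.\ \cite{CHM}.
A nonempty compact set $S\subset\R$ is \textit{uniformly perfect} if there
are $\kappa\in(0,1)$ and $r_0>0$ such that for all $x\in S$ and
$0<r\le r_0$ some $x'\in S$ satisfies $\kappa r\le|x'-x|\le r$.

\begin{lemma}\label{l:subgroup}
An additive subgroup of $\R$ containing a uniformly perfect set $S$
equals~$\R$.
\end{lemma}

\begin{proof}
Let $r_j=(\kappa/4)^jr_0$. For $x\in S$ and $j\ge0$ choose $x^{(j)}\in S$
with $4r_{j+1}\le|x^{(j)}-x|\le r_j$. Consider a point that at step $j$
either stays at its position $x$ or jumps to $x^{(j)}$. Whatever the choices,
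it converges to a point of $S$. Let $m_j(x)$ be the expected limit if the
point is at $x$ before step $j$ and the remaining choices are made by a fair
coin. Then $|m_j(x)-x|\le r_j$, and $m_j(x)$ is the mean of $m_{j+1}(x)$ and
$m_{j+1}(x^{(j)})$. So the two options at step $j$ change the expected limit
by opposite amounts, whose absolute value lies in $[r_{j+1},r_j]$.

Take $l\ge(4/\kappa)^2$ such points. Let $t$ be any number within distance
$r_{-1}$ of the sum of their expected limits. Suppose that before step $j$
this distance is at most $r_{j-1}$. Make step $j$ for the points one after
another, always moving the sum towards $t$. Since $lr_{j+1}\ge r_{j-1}$, the
sum reaches or passes $t$, and from then on it stays within $r_j$ of $t$.
By induction, $t$ is a sum of $l$ points of $S$. Thus the subgroup contains
an interval.
\end{proof}

\section{Proof of Theorem \ref{t:split}}

Let $\Sigma$ be the unit cotangent bundle of $N$, $\alpha$ its contact form,
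$g^t$ the geodesic flow and $R$ its generator. Let $e^s$ and $e^u$ be the
horocyclic vector fields, so that $dg^t(e^s)=e^{-t}e^s$ and
$dg^t(e^u)=e^te^u$. We declare the frame $e^s,R,e^u$ orthonormal.
Write $\xi=rv$ where $r>0$ and $v\in\Sigma$.

We deform $Y\cap\cO$ through hypersurfaces $\{r=\rho(c)+f(v,c)\}$, and we
identify each of them with $\Sigma\times C$. On such a hypersurface the
Hamiltonian $r-\rho-f$ has the vector field
\begin{equation}\label{e:Z}
 Z_f=R+V+\frac{W_f}{\rho+f}-\sgrad_Cf .
\end{equation}
Here $V=-\sgrad\rho$, the last term is taken in the variable $c$, and
$W_f\in\ker\alpha$ is defined by the condition $d\alpha(W_f,\cdot)=df$ on
$\ker\alpha$. The field $Z_f$ preserves a smooth volume.
The flow of $Z_0$ is $g^t\times V^t$.

We now fix some data. Let $N'\subset N$ be one of the two compact surfaces
bounded by a separating simple closed geodesic. Let $v_0\in\Sigma$ be a
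periodic point whose geodesic lies in the interior of $N'$. Let $\Delta$ be
a small open disc around $v_0$ in its weak stable manifold, so that forward
orbits of points of $\Delta$ stay over $N'$. The flow of $e^u$ is minimal
and transverse to $\Delta$. Hence there are $L>0$ and $\ep\in(0,1/100]$ with
$2L\sqrt\ep\le1$ and the following property:
\begin{equation}\label{e:hit}
 \text{every curve $\gamma\co[0,L]\to\Sigma$ with
 $|\dot\gamma-e^u|\le2\sqrt\ep$ meets $\Delta$.}
\end{equation}
Equip $C$ with the metric from Lemma \ref{l:metric} for this $\ep$.
Let $Q$ be the product metric on $\Sigma\times C$, decomposed according to
the subbundles $\R e^s$, $\R R\oplus TC$ and $\R e^u$.

Let $m=2\dim C$. Points homoclinic to the orbit of $v_0$ are dense in
$\Sigma$. Choose such points $v_1,\dots,v_m$ over $N\setminus N'$ so that the
$2m$ orbits of the points $\pm v_i$ are distinct. Let $D_i$ be a small disc
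through $v_i$ tangent to $\ker\alpha$ at $v_i$, and let
$B_i=g^{(-\delta,\delta)}D_i$ be a flow box. If the discs and $\delta$ are
small, then the boxes $\pm B_i$ are disjoint and lie over $N\setminus N'$,
and the union of the $2m$ orbits meets $B_i$ only in the central segment
$g^{(-\delta,\delta)}v_i$. Fix $\beta_i\in C_c^\infty(D_i)$ equal to 1
near~$v_i$.

A \textit{coupling} is a collection of functions
$F_i\in C_c^\infty((-\delta,\delta)\times C)$, $1\le i\le m$.
It defines a compactly supported function $f$ on $\Sigma\times C$ by
\begin{equation}\label{e:f}
 f(g^tw,c)=-\beta_i(w)\,F_i(t,V^{-t}c),\qquad w\in D_i,\ |t|<\delta .
\end{equation}
If $\tau$ is present, we define $f$ over the boxes $-B_i$ by the rule
$f\circ\tau=f$. Elsewhere $f=0$. Let $\phi_i\co C\to C$ be the
diffeomorphism generated by the time-dependent Hamiltonian $F_i$ over the
interval $(-\delta,\delta)$.

We call a coupling \textit{admissible} if the hypersurface $\{r=\rho+f\}$
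lies in $\cO$, $Q(Z_f-Z_0)<\ep$, and $Z_f$ satisfies \eqref{e:lie} with
strict inequalities on nonzero vectors. The zero coupling is admissible.
Admissibility survives $C^\infty$-small changes supported in a fixed
compact set.

\begin{lemma}\label{l:component}
Let $C'\subset C$ be compact and connected, and let $C''$ be its closed
$1$-neighborhood. Consider an admissible coupling such that the differentials
of the functions $\rho\circ\phi_1,\dots,\rho\circ\phi_m$ span $T_c^*C$ for
every $c\in C''$. Then every $Z_f$-invariant measurable set has zero or full
measure in $\Sigma\times C'$.
\end{lemma}

\begin{proof}
\textit{Step 1: a closed manifold.}
The set $C''$ is compact and connected. Choose $\sigma_1$ so that
$\sigma<\sigma_1$ on $C''$ and on $\supp f$, and a regular value
$\sigma_2>\sigma_1$ of $\sigma$. The manifold
$$
 \widehat C=\{(c,y)\in C\times\R:\sigma(c)+y^2=\sigma_2\}
$$
is closed. The field $Z_f$ lifts to $\Sigma\times\widehat C$: where $y\ne0$
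the projection is a local diffeomorphism, and near $y=0$ the lift is
$(Z_0,0)$. Divide the invariant volume by a positive function of $\sigma$
equal to 1 for $\sigma\le\sigma_1$ and to $\sqrt{\sigma_2-\sigma}$ near
$\sigma_2$. This gives a smooth invariant volume on $\Sigma\times\widehat C$.
Add a small positive multiple of $dy^2$ to $Q^c$. Then $Q$ becomes a metric
on $\Sigma\times\widehat C$. The inequalities \eqref{e:lie} persist, because
they are strict over $\supp f$ and $dy^2$ is invariant elsewhere.

Thus Lemma \ref{l:hopf} applies. We identify the invariant sheet $\{y>0\}$
with $\Sigma\times\{\sigma<\sigma_2\}$ and work in this sheet.
It suffices to show that $\Sigma\times C'$ lies in one equivalence class.

\textit{Step 2: $(v_0,c)\sim(v_0,V^tc)$ for all $c$ and $t$.}
The numbers $t$ for which this holds for all $c$ form a subgroup
$P\subset\R$. Let $\Lambda\subset\Sigma$ be the set of points whose whole
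orbits lie over $N'$. On $\Lambda\times C$ the flow is the product flow.
Hence $(v,c)\sim(g^tv,V^tc)$ for $v\in\Lambda$. For the same reason
$(v,c)\sim(v',c)$ if $v,v'\in\Lambda$ lie on one stable or unstable horocycle.

Pass to the upper half-plane, with $v_0$ on the geodesic from $\infty$
to~$0$. The limit set $\mathcal L$ of the Schottky group $\pi_1(N')$ contains
$0$ and $\infty$, and geodesics with both ends in $\mathcal L$ project into
$N'$. Fix $x\in\mathcal L\setminus\{0,\infty\}$ and let
$x'\in\mathcal L\setminus\{x,\infty\}$. Starting at $v_0$, move alternately
along stable and unstable horocycles so as to visit the oriented geodesics
$$
 (\infty,0),\quad(x,0),\quad(x,x'),\quad(\infty,x'),\quad(\infty,0).
$$
The Euclidean diameters of tangent horocycles based at $x$ and $x'$ have
product $(x-x')^2$. Hence the height gets multiplied by $(x-x')^2/x^2$, and
we arrive at $g^{-t}v_0$ where $t=2\log|1-x'/x|$. Therefore
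$(v_0,c)\sim(g^{-t}v_0,c)\sim(v_0,V^tc)$, that is, $t\in P$.

The Cantor set $\mathcal L$ is uniformly perfect \cite{BP}. So is the image
of a small open and closed piece of $\mathcal L$ under the local
diffeomorphism $x'\mapsto t$. By Lemma \ref{l:subgroup}, $P=\R$.
As a consequence,
\begin{equation}\label{e:slide}
 (g^tv_0,c)\sim(v_0,V^{-t}c)\sim(v_0,c)\qquad\text{for all $t$ and $c$.}
\end{equation}

\textit{Step 3: $(v_0,c)\sim(v_0,\phi_i(c))$.}
Along the central segment of $B_i$ the differential of \eqref{e:f} vanishes
on $\ker\alpha$. Hence $W_f=0$ over the whole orbit of $v_i$.
By \eqref{e:Z}, the curve $(g^tv_i,V^tc(t))$ is a trajectory of $Z_f$
provided that $\dot c(t)=\sgrad F_i(t,\cdot)$. So there is a trajectory equal
to $(g^tv_i,V^tc)$ for $t\le-\delta$ and to $(g^tv_i,V^t\phi_i(c))$ for
$t\ge\delta$. Since $v_i$ is homoclinic, for suitable $t_\pm$ this trajectory
approaches that of $(g^{t_-}v_0,c)$ in the past and that of
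$(g^{t_+}v_0,\phi_i(c))$ in the future, at the rate $O(e^{-|t|})$.
Now use \eqref{e:slide}.

\textit{Step 4: conclusion.}
By Steps 2 and 3, the equivalence classes in the fiber over $v_0$ are
invariant under the flows $\phi_i^{-1}V^t\phi_i$. Their generators
$-\sgrad(\rho\circ\phi_i)$ span the tangent space at every point of $C''$.
Hence each point of $C''$ is interior to its class in this fiber.
Since $C''$ is connected, $\{v_0\}\times C''$ lies in one class.

Take any point of $\Sigma\times C'$ and follow the curve from
Lemma \ref{l:hopf}(i) for time $L$, parametrized so that the $e^u$-component
of its velocity is~1. The rest of the velocity has norm at most
$2\sqrt\ep$. So the curve stays over $C''$, and by \eqref{e:hit} it contains
a point $(v,c)$ with $v\in\Delta$. The forward orbit of $v$ avoids the boxes
and approaches that of some $g^tv_0$. Hence
$(v,c)\sim(g^tv_0,c)\sim(v_0,c)$, and we are done.
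\end{proof}

\begin{lemma}\label{l:generic}
Let $C''\subset C$ be compact. Every coupling has arbitrarily small
perturbations, supported in a fixed compact set, for which the differentials
of the functions $\rho\circ\phi_i$ span $T^*_cC$ for all $c\in C''$.
\end{lemma}

\begin{proof}
Choose a finite-dimensional space $\mathcal P\subset C_c^\infty(C)$ that
realizes all 2-jets at every point of $C''$. Let $\chi_P$ be the time-one map
of the Hamiltonian $P\in\mathcal P$. The map $\phi_i\circ\chi_P$ is generated
by $F_i+b(t)\,P\circ(\phi_i^t)^{-1}$, where $\phi_i^t$ is the isotopy of
$F_i$ and $b\in C_c^\infty(-\delta,\delta)$ has integral~1. For small $P$
this is a small perturbation of~$F_i$.

Put $\rho_i=\rho\circ\phi_i$. The derivative of the map
$P\mapsto d_c(\rho_i\circ\chi_P)$ at zero is $P\mapsto\pm d_c\{\rho_i,P\}$.
If $d_cP=0$, this is, up to sign, the Hessian of $P$ applied to the nonzero
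vector $\sgrad\rho_i(c)$. So the derivative is onto $T_c^*C$. Hence the map
$$
 (c,P_1,\dots,P_m)\mapsto
 \bigl(d_c(\rho_1\circ\chi_{P_1}),\dots,d_c(\rho_m\circ\chi_{P_m})\bigr)
 \in(T^*C)^{\oplus m}
$$
is a submersion near $C''\times\{0\}$. The $m$-tuples that do not span form
a finite union of submanifolds of codimension at least
$m-\dim C+1>\dim C$. So almost every small $(P_1,\dots,P_m)$ avoids them for
all $c\in C''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:split}]
Fix a compact neighborhood of $Y$ and a sequence $\varphi_1,\varphi_2,\dots$
dense in the unit ball of the space of continuous functions on it.
For a Hamiltonian $H'$ close to $H$, with flow $\Phi^t$ and Liouville measure
$\mu$, let
$$
 D(H',\varphi,T)=\int\Bigl|\frac1T\int_0^T\varphi\circ\Phi^t\,dt
 -\int\varphi\,d\mu\Bigr|\,d\mu .
$$
For fixed $\varphi$ and $T$ this is continuous in $H'$.

We construct admissible couplings, with functions $f_j$, and diffeomorphisms
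$\Theta_j$ of $X$. Each $\Theta_j$ is compactly supported in $\cO$ and in our
neighborhood of $Y$, changes only the coordinate $r$, commutes with $\tau$,
and sends $Y\cap\cO$ to $\{r=\rho+f_j\}$. We put
$H_j=H\circ\Theta_j^{-1}$ and start from $f_0=0$, $\Theta_0=\mathrm{id}$.

Suppose that $H_{j-1}$ is constructed. Choose a compact connected set
$C'\subset C$ such that $\Sigma\times C'$ has measure greater than $1-1/j$
in its energy surface. By Lemma \ref{l:generic}, an arbitrarily small
perturbation of the coupling satisfies the assumptions of
Lemma \ref{l:component}. This defines $f_j$. To obtain $\Theta_j$, compose
$\Theta_{j-1}$ with the map $r\mapsto r+\chi\cdot(f_j-f_{j-1})$. Here
$\chi\in C_c^\infty(\cO)$ is a $\tau$-invariant cut-off function, fixed
beforehand and equal to 1 on the compact part of $\{r=\rho+f_{j-1}\}$ where
the perturbation takes place.

If the perturbation is small, the measure of $\Sigma\times C'$ is still
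greater than $1-1/j$. By Lemma \ref{l:component}, time averages for the flow
of $H_j$ are almost everywhere constant on this set. Hence there is
$T_j\ge j$ such that $D(H_j,\varphi_i,T_j)<5/j$ for all $i\le j$.

Each step can be made as small as we wish. So we can arrange that $\Theta_j$
converges in $C^\infty$ to a diffeomorphism $\Theta$ arbitrarily close to the
identity, and that $H_\infty=H\circ\Theta^{-1}$ satisfies
$D(H_\infty,\varphi_i,T_j)\le6/j$ for all $i\le j$. By the ergodic theorem
the time average of every $\varphi_i$ is constant. Thus the flow of
$H_\infty$ is ergodic. It is clear that $H_\infty$ is $\tau$-invariant.

It remains to show that the entropy is positive. The diffeomorphism $\Theta$
agrees with the identity to all orders on $X\setminus\cO$. Hence the set
$Y\setminus\cO$, which is invariant under the flow of $H$, is also invariant
under that of $H_\infty$. Its complement in the new energy surface has full
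measure and is the hypersurface $\{r=\rho+f\}$, where $f=\lim f_j$.
There $\sgrad H_\infty=\lambda Z_f$ for a nowhere vanishing function
$\lambda$. Reversing time if necessary, we assume that $\lambda>0$.

The field $Z_f$ satisfies \eqref{e:lie} and $Q(Z_f-Z_0)\le\ep$.
Under its flow the vector $e^u$ stays in $K^u_{4\ep}$, hence at a definite
angle to $Z_f$, and by \eqref{e:expand} it grows exponentially.
Along almost every trajectory of $H_\infty$ the time of $Z_f$ grows at least
linearly, by the ergodic theorem applied to $\min(\lambda,1)$. Almost every
trajectory also returns at arbitrarily large times to a compact subset of
$\Sigma\times C$, where $Q$ is comparable to any fixed metric on $X$.
So the largest Lyapunov exponent is positive. By Pesin's formula \cite{Pe},
so is the entropy.
\end{proof}

\section{Proof of Theorem \ref{t:integrable}}

We show that the energy surface splits after a small perturbation.
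We treat the case when a reversal $\tau$ is given. If there is none,
everything concerning $\tau$ should be skipped.

Replace $X$ by a relatively compact neighborhood of $Y$ foliated by compact
regular level surfaces of $H$. Then $dh\ne0$ on the open set
$\cI=I(X^\circ)$. Since $\tau$ is anti-symplectic, we have
$\tau(\theta\cdot x)=(-A^T\theta)\cdot\tau(x)$ for $\theta\in\T^k$.
We use an $A$-invariant Euclidean norm on $\R^k$.

Let $d=n-k\ge4$. The \textit{standard space} is
$$
 \cS=T^*\T^k\times T^*\R\times T^*\R^3\times T^*\R^{d-4},
$$
with coordinates $(\theta,I)$, $(q,p)$, $(y,p_y)$ and $z'$ on the factors.
A \textit{chart} is an equivariant symplectic embedding of a $\T^k$-invariant
open subset of $\cS$ into $X^\circ$ that preserves $I$. By the equivariant
Darboux theorem, every orbit is the image of a torus
$\T^k\times\{(I_0,0)\}$ under a chart. For a smooth path $I(q)$ we put
$$
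 \Gamma_q=\{I=I(q),\ p=0,\ y=p_y=0,\ z'=0\}\cap\{\text{the coordinate $q$ has
 the given value}\}.
$$
This is a single $\T^k$-orbit in $\cS$. The first lemma connects two charts
by a chart along a path.

\begin{lemma}\label{l:arc}
Let $K\subset X^\circ$ be a compact set, invariant under $\T^k$ and $\tau$,
such that $Y^\circ\setminus K$ is connected. For $i=0,1$ let $h(I_i)=1$, put
$I(q)=I_i$ for $q$ near $i$, and let $\varphi_i$ be a chart defined near
$\Gamma_i$. Assume that the orbits $\varphi_0(\Gamma_0)$ and
$\varphi_1(\Gamma_1)$ are distinct and are not exchanged by $\tau$, and that
$\varphi_i(\Gamma_q)$ is disjoint from $K$ for $q\in(0,1)$ near $i$.

Then $I(q)$ extends to a path $[0,1]\to\{h=1\}$, and there is a chart
$\varphi$ defined near $\Gamma=\bigcup_{q\in[0,1]}\Gamma_q$, such that
$\varphi=\varphi_i$ near $\Gamma_i$, $\varphi(\Gamma_q)$ is disjoint from $K$
for $0<q<1$, and $\varphi(\Gamma)$ is disjoint from $\tau\varphi(\Gamma)$.
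\end{lemma}

\begin{proof}
The manifold $(Y^\circ\setminus K)/\T^k$ is connected and has dimension at
least~8, and $\tau$ acts on it freely. By general position, the two given
germs of arcs extend to an embedded arc in it that is disjoint from its
$\tau$-image. Lift this arc to a path $x(q)$ in $Y^\circ$ which near the ends
is given by $\theta=0$ in the charts $\varphi_i$. Put $I(q)=I(x(q))$.
Define an equivariant embedding $j\co\Gamma\to X^\circ$ by sending the point
$\theta$ of $\Gamma_q$ to $\theta\cdot x(q)$. It preserves the restrictions
of the symplectic forms. Indeed, $T\Gamma$ is spanned by the vectors
$\partial/\partial\theta_l$ and one more vector, and
$\omega(\partial/\partial\theta_l,\cdot)=-dI_l$ on both sides.

Next we extend $dj$ to a symplectic isomorphism of the ambient tangent spaces
along $\Gamma$. By equivariance it suffices to do this for $\theta=0$.
For each $q$ an extension exists by Witt's theorem. The extensions form a
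coset of the pointwise stabilizer of a subspace in the symplectic group.
This stabilizer is connected, being a semidirect product of a smaller
symplectic group and a unipotent group. The symplectic Gram matrix is a
submersion on the space of linearly independent tuples of vectors, and the
symplectic group is transitive on its fibers. Therefore the extensions for
all $q$ form a manifold that submerses onto $[0,1]$. A surjective submersion
onto an interval with connected fibers has a section with prescribed germs at
the ends. So the extension can be chosen smooth and equal to $d\varphi_i$
near the ends.

Using invariant tubular neighborhoods, extend $j$ to an equivariant
diffeomorphism near $\Gamma$ that has this derivative along $\Gamma$ and
equals $\varphi_i$ near $\Gamma_i$. The pull-back of $\omega$ agrees with the
standard form at all points of $\Gamma$ and near its ends. Moser's argument,
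with the primitive given by the radial homotopy of the tubular neighborhood,
corrects the map to a symplectic one. The correction is equivariant and is
the identity on $\Gamma$ and near the ends. The resulting map preserves $I$
up to a constant, and the constant is zero on $\Gamma$.
\end{proof}

Given a symplectic surface $\Omega$, the \textit{model space} is
\begin{equation}\label{e:model}
 T^*N\times\Omega\times T^*\R^{d-3}\times(\T^k\times\cI),
\end{equation}
with points $(\xi,u,z,\theta,I)$. Its dimension is $2n$. Given a smooth
function $a$ on $\Omega\times\cI$, we put
$$
 G=a(u,I)-|\xi|^2-|z|^4 .
$$
The next lemma is the main construction of this section.

\begin{lemma}\label{l:fill}
There exist $\Omega$, $a$, and a symplectic embedding
$\Psi\co\{G>0\}\to X^\circ$ preserving $I$, with the following properties.

1. The set $\{a\ge\delta\}$ is compact for every $\delta>0$.

2. The set $\{a>0,\ h(I)=1\}\subset\Omega\times\cI$ is connected.

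3. For each $I$, the Hessian of $a(\cdot,I)$ is degenerate at every critical
point where $a>0$.

4. The image of $\Psi$ contains almost every point of $Y$.

5. The image is $\tau$-invariant. In the model, $\tau$ preserves $G$ and is
the product of $\xi\mapsto-\xi$ and an involution of the remaining factors.
\end{lemma}

\begin{proof}
We assemble the image from blocks and links.

\textit{Step 1: blocks.}
Fix a smooth embedding $N\subset\R^3$, unrelated to the hyperbolic metric.
Let $\nu$ be its unit normal, and $s_0>0$ the width of a tubular
neighborhood. For a smooth positive function $\lambda(q)$, the map
$$
 (q,x,s)\mapsto(q,\ \lambda(q)x+s\nu(x)),\qquad x\in N,\ |s|<s_0\lambda(q),
$$
is a diffeomorphism onto an open subset of $\R\times\R^3$. Write
$z=(s,p_s,z')$. Take the cotangent lift of this map and multiply it by the
identity in $z'$, $\theta$ and $I$. We get a symplectic embedding $J_\lambda$
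of an open part of \eqref{e:model}, with $\Omega=T^*\R$ and $u=(q,p)$, into
$\cS$. It preserves $q$. If $\lambda$ is constant, it also preserves $p$ and
commutes with rotations and translations of the $(q,p)$-plane.

Fix a smooth non-increasing function $\beta\co\R\to[0,1]$ that is positive
exactly on $(-\infty,1)$. Fix a smooth odd non-decreasing function $\zeta$
with $\zeta(t)=t$ for $|t|\le\frac14$ and $\zeta(t)=\frac13$ for
$t\ge\frac12$. Fix a positive $\kappa<\min(s_0,\frac3{16})$.
For a small constant $\lambda>0$ and a point $I_0$ with $h(I_0)=1$, let
$$
 b(I)=(\kappa\lambda)^4\beta\bigl(|I-I_0|^2/\lambda^2\bigr),\qquad
 w=3\lambda\,\zeta(q/\lambda)\,\zeta(p/\lambda),\qquad a=b(I)-w^4 .
$$
A \textit{block} of size $\lambda$ is the image of the compact set
$$
 \{|q|\le\lambda,\ |p|\le\lambda,\ |I-I_0|\le\lambda,\ G\ge0\}
$$
under $J_\lambda$ followed by a chart.

Where $a\ge0$ we have $|w|\le\kappa\lambda$, hence
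$\min(|q|,|p|)<\lambda/4$. So the projection of a block to the $(q,p)$-plane
is a thin cross. In this cross $dw$ vanishes only at the origin. Hence $w=0$
at every critical point of $a(\cdot,I)$, and the Hessian there is zero.
On the arm $q\ge\lambda/2$ we have $a=b(I)-p^4$. We call the section
$q=\lambda$ an \textit{end} of the block. To this end we attach
a \textit{horn}, namely the image under the chart of the set
$$
 \{\lambda\le q\le2\lambda,\ \ y\in\lambda_*(q)N,\ \
 I=I_0,\ p=0,\ p_y=0,\ z'=0\}\subset\cS .
$$
Here $\lambda_*$ is smooth and non-increasing, equals $\lambda$ near
$q=\lambda$, and vanishes only at the \textit{tip} $q=2\lambda$.
The other three ends and horns are obtained by quarter turns of the
$(q,p)$-plane.

Let $\iota$ be the anti-symplectic involution that sends $(\theta,I)$ to
$(-A^T\theta,AI)$ and changes the signs of all other momenta. It acts both on
$\cS$ and on the model, and $J_\lambda\iota=\iota J_\lambda$. If $\varphi$ is
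a chart, then so is $\tau\varphi\iota$. Thus the $\tau$-image of a block is a
block, which we call its \textit{mirror}.

\textit{Step 2: links.}
Suppose that we have finitely many disjoint blocks, some of whose ends are
joined by links as described below, and that the whole collection is
$\tau$-invariant. Let $K$ be the union of the blocks, the links, and the
horns at the free ends.

We claim that $Y^\circ\setminus K$ is connected. The union $K'$ of the blocks
and links is the image of a set $\{(u,I)\in S,\ G\ge0\}$ with $S$ compact,
under an embedding defined on a neighborhood of this set. So $K'\cap Y^\circ$
has a neighborhood in $Y^\circ$ of the form
$$
 \{(u,I)\in U,\ \ |\xi|^2+|z|^4<\max(a,0)+\delta\},
$$
where $U$ is open in $\{h=1\}$. Each component of this neighborhood stays
connected when $K'$ is removed. Indeed, every remaining point is joined
radially to the connected shell where $|\xi|^2+|z|^4>\max(a,0)$.
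Hence $Y^\circ\setminus K'$ is connected. The horns have codimension at
least 5 in $Y^\circ$, and the claim follows.

Now take two free ends that belong to different blocks and are not mirrors
of each other. Let $b_0$ and $b_1$ be the functions $b$ of these blocks.
Rotate and translate the coordinates $(q,p)$ in the two charts so that the
first block and its horn lie in $\{q\le0\}$, with the tip at $\Gamma_0$, and
the second ones lie in $\{q\ge1\}$, with the tip at $\Gamma_1$. The two ends
are then sections $q=q_0<0$ and $q=q_1>1$.

Apply Lemma \ref{l:arc}. The three charts agree near the tips. Together they
give a local diffeomorphism that is injective on the compact set made of the
two blocks, the two horns and $\Gamma$. So they give a single chart $\varphi$
on a neighborhood of this set. The two horns and $\Gamma$ form the set
$$
 \{q_0\le q\le q_1,\ \ y\in\lambda_*(q)N,\ \
 I=I(q),\ p=0,\ p_y=0,\ z'=0\},
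$$
where $\lambda_*$ is continuous and vanishes exactly on $[0,1]$.
Approximate $\lambda_*$ uniformly by a smooth positive function $\lambda$
that agrees with it near $q_0$ and $q_1$. Put
$$
 b(q,I)=\chi_0(q)b_0(I)+\chi_1(q)b_1(I)
 +\delta\,\chi(q)\,\beta\bigl(|I-I(q)|^2/\delta^2\bigr),
 \qquad a=b(q,I)-p^4 .
$$
Here $\chi_i$ is a monotone cut-off function equal to 1 near $q_i$, and
$\chi\le1$ is positive on $(q_0,q_1)$ and vanishes to infinite order at the
endpoints. The \textit{link} is the image of
$$
 \{q_0\le q\le q_1,\ (q,I)\in\supp b,\ G\ge0\}
$$
under $\varphi\circ J_\lambda$.

Choose first $\lambda$ close to $\lambda_*$, and then $\delta$ and the
supports of $\chi_i$ small. Then the link is well defined and lies in an
arbitrarily small neighborhood of the union of the two ends, the two horns
and $\varphi(\Gamma)$. We discard these two horns. The link meets the rest of
$K$ only in the two ends, and it is disjoint from its mirror, which we add
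as well. At the ends, the functions $a$ and the embeddings fit together
smoothly. A critical point of $a(\cdot,I)$ in a link has $p=0$, so its
Hessian is degenerate.

\textit{Step 3: induction.}
Start with a small block which, together with its horns, is disjoint from its
mirror. Join one of its ends by a link to the mirror of another of its ends.
This makes the initial configuration connected.

Suppose that a finite connected configuration $K$ is constructed.
In a chart modulo $\T^k$, a block of size $\lambda$ is a copy of a fixed set
under a homothety with ratio $\lambda$. (Under this homothety $\xi$ is
multiplied by $\lambda^2$, and $u$, $z$, $I-I_0$ by $\lambda$.) Hence there
are constants $R_0$ and $c_0>0$, independent of the chart and of $I_0$, such
that for small $\lambda$ the block and its horns lie in the ball of radius
$R_0\lambda$, and the part $\{G>0\}$ of the block takes up at least the
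fraction $c_0$ of the measure of this ball on the surface $\{h=1\}$.
Cover half of the measure of $Y^\circ\setminus K$ by finitely many disjoint
chart domains outside $K$, arranged in mirror pairs, and pack them with
small disjoint balls centered on $\{h=1\}$. This gives finitely many new
blocks, in mirror pairs, that cover a fixed fraction of the measure of
$Y^\circ\setminus K$. Together with their horns they are disjoint from $K$
and from each other.

Attach the new blocks one mirror pair at a time. Each time use a link to the
oldest free end of the connected part, and the mirror of this link.
Repeat the whole procedure indefinitely, with the sizes $\lambda$ of the
blocks and the numbers $\delta$ tending to zero. Every end is eventually
used.

For each block or link, take the set of those $(q,p)$ for which $a>0$ for
some $I$. Glue these plane sets along the segments that correspond to the
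ends. The gluing maps are rotations and translations, so we obtain a
symplectic surface $\Omega$, a smooth function $a$ on $\Omega\times\cI$, and
an embedding $\Psi$.

Only finitely many blocks and links meet $\{a\ge\delta\}$ for a given
$\delta>0$, which gives the first assertion. The second one holds because
the configuration is connected and the set in question is connected in every
block and link. Here we use that small balls centered on the hypersurface
$\{h=1\}$ meet it in discs. The third assertion was checked above.
The fourth follows since the measure of $Y^\circ\setminus K$ tends to zero,
while the horns and the set $\{G=0\}$ are null in $Y^\circ$.
The fifth holds by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:integrable}]
Identify $\{G>0\}$ with its image under $\Psi$. Let $\psi_j$ be smooth
unbounded functions on $\R$ that vanish on $(-\infty,1/j]$ and have positive
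derivative on $(1/j,\infty)$. By Lemma \ref{l:fill}, each $\psi_j(G)$ is a
compactly supported smooth function on $X$. Let $\psi=\sum\delta_j\psi_j$
with very small $\delta_j>0$. Then $\psi$ is smooth, and
$$
 H_1=H-\psi(G)
$$
is a smooth $\tau$-invariant function, arbitrarily $C^\infty$-close to $H$.
Let $\partial_h$ denote differentiation in $I$ along $\nabla h/|\nabla h|^2$.
We may also assume that
\begin{equation}\label{e:small}
 |\partial_h\psi(G)|<1 .
\end{equation}
By Theorem \ref{t:split} it suffices to show that the energy surface $Y_1$ of
$H_1$ splits compatibly with $\tau$.

Outside $\{G>0\}$ the surface $Y_1$ coincides with $Y$, and this part is
null. Inside, its equation is $h(I)-1=\psi(G)$. Equivalently, $h(I)>1$ and
$G=\gamma(I)$, where $\gamma(I)=\psi^{-1}(h(I)-1)>0$. Put
\begin{gather*}
 C=\{(u,z,\theta,I): h(I)>1,\ \ a(u,I)-|z|^4>\gamma(I)\},\\
 \rho=\bigl(a(u,I)-|z|^4-\gamma(I)\bigr)^{1/2},
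\end{gather*}
and $\cO=\{(\xi,c):\xi\ne0,\ c\in C,\ G>0\}$. Then
$Y_1\cap\cO=\{|\xi|=\rho(c)\}$. This set has full measure in $Y_1$, because
$\{\xi=0\}$ has codimension two in $X$. The last assertion of
Lemma \ref{l:fill} gives compatibility with $\tau$. It remains to check that
$C$ is connected and $\rho$ is quiet.

Contracting $z$ to zero reduces connectedness to that of the set
$$
 \{(u,I): 0<h(I)-1<\psi(a(u,I))\} .
$$
Move a point of this set along $-\partial_h$. By \eqref{e:small}, the
positive quantity $\psi(a)-(h-1)$ increases. So as long as $h>1$ the point
stays in a compact set $\{a\ge\delta\}$, and it reaches the hypersurface
$\{a>0,\ h=1\}$. This hypersurface is connected. Hence our set is the
interior of a connected manifold with boundary, and it is connected.

By \eqref{e:small}, applied where $G=\gamma$, we have
$\partial_h\rho^2=\partial_ha-1/\psi'(\gamma)<0$. So $\rho$ has no critical
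points. The functions $\rho$ and $I$ are first integrals, and
$\sigma=1/\rho+1/\gamma$ is proper by the first assertion of
Lemma \ref{l:fill}.

Finally consider the Lyapunov exponents. The flows of $\rho$ and $\rho^2$
differ by multiplying time by a first integral, which adds only a linearly
growing term to the derivative. So we may work with $\rho^2$. Its flow
rotates $z$ with a speed depending on $|z|$, which gives linear growth.
In the variables $(I,u,\theta)$ the derivative is block triangular.
Its diagonal blocks are two identity matrices and the derivative of the
Hamiltonian flow of $a(\cdot,I)$ on the surface $\Omega$.

For an ergodic compactly supported measure, $I$ is constant and the
projection to $\Omega$ is ergodic. If this projection is concentrated at a
critical point, then the linearized field has zero trace and zero
determinant, so it is nilpotent. Otherwise the direction of the flow has
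exponent zero, and the other exponent vanishes by preservation of area.
Thus $\rho$ is quiet.
\end{proof}

\section{Proof of Theorem \ref{t:finsler}}

Let $X=T^*M\setminus0$, let $H$ be the Riemannian norm, and let $\tau$ be
multiplication by $-1$ in the fibers. We identify $T^*M$ with $TM$ by means
of the metric.

\begin{lemma}\label{l:examples}
The Hamiltonian $H$ is integrable with $k$ frequencies, where
$k=\operatorname{rank}M$ in case (i) and $k=1$ in case (ii).
In both cases $\tau$ is a reversal.
\end{lemma}

\begin{proof}
In case (ii) the geodesic flow has a common period by Wadsley's theorem
\cite{Wa}. So a constant multiple $I$ of $H$ generates an effective circle
action. Let $X^\circ$ be the set where this action is free. Its complement is
a finite union of fixed sets of nontrivial finite subgroups. These are conic
symplectic submanifolds of codimension at least two. Hence $Y^\circ$ is
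connected and has full measure. We have $I\circ\tau=I$, and no orbit is
$\tau$-invariant because no geodesic is its own reverse.

In case (i) we use standard facts about symmetric spaces, see \cite{He}.
Write $M=\mathsf G/\mathsf K$, where $\mathsf G$ is the identity component of
the isometry group, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the
Cartan decomposition. Let $\fa\subset\mathfrak p$ be a maximal abelian
subspace, $\fa_+$ an open Weyl chamber, and $\mathsf L$ the centralizer of
$\fa$ in $\mathsf K$. The group $\mathsf K$ is generated by its identity
component and the finite group $\mathsf K\cap\exp\fa\subset\mathsf L$.
Therefore the map $(g\mathsf L,Z)\mapsto g_*Z$ identifies
$\mathsf G/\mathsf L\times\fa_+$ with the set $X^\circ$ of regular vectors.
The unit regular vectors form a connected set of full measure.

The torus $\exp\fa/(\mathsf K\cap\exp\fa)$ acts on $X^\circ$ by right
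multiplication in the first factor. Geometrically, it moves a vector by
parallel translation along the maximal flat tangent to it. A nontrivial
element moves the base point, so the action is free. The canonical 1-form is
$\langle Z,g^{-1}dg\rangle$, where the metric on $\mathfrak p$ is extended to
an invariant scalar product on $\mathfrak g$ with
$\mathfrak k\perp\mathfrak p$. The action preserves this form. Hence it is
Hamiltonian with moment map $I=Z$, and $H=|I|$.

We have $I\circ\tau=-w_0I$, where $w_0$ is the element of the Weyl group that
sends $-\fa_+$ to $\fa_+$. The vectors $v$ and $-v$ have the same base point,
so they never lie on one orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finsler}]
In both cases $\dim M-k\ge4$. By Lemma \ref{l:examples} and
Theorem \ref{t:integrable}, there is a $\tau$-invariant Hamiltonian $H'$,
arbitrarily $C^\infty$-close to $H$, whose flow on $Y'=\{H'=1\}$ is ergodic
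and has positive entropy. The hypersurface $Y'$ is $C^\infty$-close to the
unit cosphere bundle of $g$. So it meets every cotangent space in a centrally
symmetric sphere with positive definite second fundamental form.
These spheres are the unit spheres of the dual norms of a reversible Finsler
metric, and this metric is $C^\infty$-close to $g$. Under the Legendre
transform its geodesic flow becomes the Hamiltonian flow of the dual norm on
$Y'$, which is a smooth time change of the flow of $H'$. Hence the geodesic
flow is ergodic and has positive metric entropy.
\end{proof}

\end{document}
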